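\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\mean}{\mathfrak m}
\newcommand{\id}{\operatorname{id}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\slice}{\operatorname{slice}}
\newcommand{\Witt}{\operatorname{Witt}}
\newcommand{\Homeo}{\operatorname{Homeo}}

\begin{document}

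\title{The Hilbert--Smith conjecture for nearly compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Hilbert--Smith conjecture, proved by Pardon in dimension three and recently by OpenAI in general, says that a connected manifold has no small compact groups of homeomorphisms. We prove a quantitative extension, in every dimension, to groups which need not have compact closure. Let $G$ be any group of homeomorphisms of $\RR^n$ with uniformly bounded orbits. Suppose that in the uniform metric $G$ is covered by $m$ sets of diameter $r$, and by finitely many sets of diameter $e^{-Cm^2}r$, where $C=C(n)$. Then each element of $G$ has an entire orbit inside every ball of radius $5r$. The result holds locally, and letting $r\to0$ for compact $G$ recovers the conjecture. The proof replaces a homeomorphism by a finite order symmetry of a controlled Hermitian form, and shows that this symmetry has an approximate fixed point.

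MSC 2020 Primary: 57S10, 57S05. Secondary: 37B05, 19G12, 57R67.
\end{abstract}

\section{Introduction}

The following statement, long known as the Hilbert--Smith conjecture, is the version of Hilbert's Fifth Problem for transformation groups.

\begin{theorem}\label{hs}
A locally compact group with a faithful continuous action on a connected $n$-manifold is a Lie group.
\end{theorem}

For $n\leq2$ this is in Montgomery--Zippin \cite{mz}, and the case $n=3$ is the theorem of Pardon \cite{pardon}. Differentiable, Lipschitz and quasiconformal actions were treated by Bochner--Montgomery \cite{bm}, Repov\v s--\v S\v cepin \cite{rs} and Martin \cite{martin}. A proof for all $n$ appears in a recent preprint of OpenAI \cite{openai}. As explained in \cite[\S1]{pardon}, Theorem \ref{hs} is equivalent to the nonexistence of faithful actions of the $p$-adic integers $\ZZ_p$. It is also equivalent to the statement that a \emph{compact} group of homeomorphisms with sufficiently small orbits is trivial, which for compact Lie groups is Newman's theorem \cite{newman}.

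Noncompact groups with small orbits are plentiful: any group supported in a small ball is one. Theorem \ref{hs} says that they are not totally bounded, but it does not say by how much they fail to be. In this paper we give such an estimate. We write $\BB(y,r)$ for a closed Euclidean ball, and we measure diameters of sets of maps in the uniform metric $\|f-g\|=\sup_x|f(x)-g(x)|$.

\begin{theorem}\label{main}
For every $n\geq1$ there is a constant $C$ with the following property. Let $V\subseteq\RR^n$ be open, and let $G\subseteq\Homeo(V)$ be any subgroup with $\|g-\id\|\leq1$ for all $g\in G$. Suppose that for some $r>0$ and $m\geq1$:\\
\indent i.\ $G$ is a union of $m$ sets of diameter at most $r$.\\
\indent ii.\ $G$ is a union of finitely many sets of diameter at most $e^{-Cm^2}r$.\\
Then for every $g\in G$ and every $y$ with $\BB(y,C)\subseteq V$, the ball $\BB(y,5r)$ contains an entire orbit $\{g^jx\}_{j\in\ZZ}$.
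\end{theorem}

There is no bound on the number of sets in (ii), and no equicontinuity is assumed.

Theorem \ref{main} implies Theorem \ref{hs} as follows. Let $\ZZ_p$ act on a connected manifold, and take a chart $\RR^n$ centered at any point. Some $G=p^a\ZZ_p$ moves the points of $\BB(0,C+1)$ by at most $\frac12$. Let $V$ be the $G$-orbit of the interior of this ball. By compactness, (i) and (ii) hold for every $r$, with $m$ depending on $r$. Letting $r\to0$, we see that $G$ fixes every $y$ with $|y|<1$. The action is therefore locally of finite order, so by Newman's theorem it is not faithful (see \cite[\S4.1]{pardon}).

For a homeomorphism $T$, let $\omega(T)$ be the supremum of the diameters of its orbits. The cosets of $\langle T^a\rangle$ in $\langle T\rangle$ have diameter $\omega(T^a)$, so after rescaling we obtain the following.

\begin{corollary}\label{powers}
Let $T\in\Homeo(\RR^n)$ with $\omega(T)<\infty$, and let $r>0$. If $\omega(T^a)\leq r$ and $\omega(T^b)\leq e^{-Ca^2}r$ for some $a,b\geq1$, then every ball of radius $5r$ contains an orbit of $T$.
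\end{corollary}

A generator of a $\ZZ_p$ action has $\omega(T^{p^j})\to0$ on compact sets, and the corollary shows that two terms of this sequence already give an obstruction. The case $a=b$ is a stable form of Newman's theorem, in which $T^a$ has small orbits instead of being the identity. To our knowledge this is new even for $a=2$ and $T$ a diffeomorphism.

We shall in fact prove a more general statement, in which near compactness is required only of what can be seen through a map $f$. Theorem \ref{main} is the case $f=\id$, $T=g$.

\begin{theorem}\label{general}
For every $n\geq1$ there is a constant $C$ with the following property. Let $V\subseteq\RR^n$ be open, let $T\in\Homeo(V)$ with $\omega(T)\leq1$, and let $f:V\to\RR^n$ be continuous with $\|f-\id\|\leq1$. Suppose that the set $\{f\circ T^j\}_{j\in\ZZ}$ satisfies (i) and (ii). Then for every $y$ with $\BB(y,C)\subseteq V$, there is $x\in V$ such that $f(T^jx)\in\BB(y,5r)$ for all $j\in\ZZ$.
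\end{theorem}

\begin{corollary}\label{factors}
Let $T\in\Homeo(\RR^n)$ with $\omega(T)<\infty$, and let $f:\RR^n\to\RR^n$ satisfy $\|f-\id\|<\infty$. If $\{f\circ T^j\}_{j\in\ZZ}$ is equicontinuous, then every fiber of $f$ contains an orbit of $T$.
\end{corollary}

\begin{proof}
Rescale so that both bounds are at most $1$. Given $y$, let $V$ be the union of the orbits meeting the interior of $\BB(y,C+1)$. By Arzel\`a--Ascoli, Theorem \ref{general} applies on $V$ for every $r$. Take a limit point of the resulting points $x$ as $r\to0$.
\end{proof}

\begin{remark}
In Theorem \ref{main} one cannot ask for fixed points, since Kuperberg--Reed \cite{kr} construct a flow on $\RR^3$ with uniformly bounded trajectories and no compact trajectories. Nor can one ask for \emph{all} orbits to be small. Let $T$ rotate $\RR^3$ about the third axis, through an angle which depends on $(x_1^2+x_2^2,x_3)$, equals $\pi$ on a very thin cylinder of length $\frac12$, and vanishes outside a slightly larger cylinder. Conjugating $T$ by a homeomorphism supported in the smaller cylinder does not change $T^2$, whose orbits are tiny, but it can create an orbit of $T$ of diameter $\frac14$.

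We do not know whether the factor $e^{-Cm^2}$ can be replaced by a constant independent of $m$. The exponential loss comes from Lemma \ref{fixed}.
\end{remark}

\subsection{Rough outline of the proof of Theorem \ref{general}}

The hypotheses give no modulus of continuity for the iterates of $T$, so we cannot pass to a limiting action of a compact group. We instead construct a group action at the level of chain complexes.

We first take Fourier coefficients of $f$ along orbits. This gives a $T$-invariant map $\hat f_1$ close to the identity, and eigenfunctions $\hat f_\lambda$ with eigenvalues $\lambda\neq1$. They may be discontinuous, but by (ii) their local oscillation $\delta$ is very small. By (i), it is enough to find a point where $\hat f_1$ is near $y$ and at most $2m^2$ specified eigenfunctions nearly vanish. Together these functions map $V$ to a space $Y$, on which $T$ is closely imitated for a long time by an isometry $\tau$ with $\tau^k=1$.

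Next we regard the cellular chains of a large cube in $V$ as a Poincar\'e complex with control $O(\delta)$ over $Y$. It has finite rank, so $T^k$ satisfies a polynomial equation up to controlled homotopy. The degree of this polynomial is enormous, but that costs nothing, because linear combinations do not worsen control. On the summand where $T^k$ is unipotent, the semisimple part of $T$ is an action of $\ZZ/k$.

Cutting along $n$ hyperplanes turns this summand into a $\ZZ/k$-invariant controlled Hermitian form, located where $\hat f_1$ is near $y$. Since $T$ has bounded orbits, the equivariant signature of this form is a nonzero multiple of the trivial representation. Finally we show, by an explicit computation with Laurent polynomials, that the support of any such form contains an approximate common zero of the eigenfunctions.

\subsection{Acknowledgements}

The idea of attacking Theorem \ref{hs} through signatures and triangular Witt groups is due to \cite{openai}, which works with sheaves and the characters of an actual $\ZZ_p$ action. The use of cofinality, and of the form $[\phi]+[(2e-1)\phi]$ in place of the image of an idempotent $e$, also appear there; see Ranicki--Weiss \cite{rw} for an antecedent. We use no result of \cite{openai}. The cutting procedure of Section \ref{slicing} is standard in controlled topology \cite{ranicki,cp}. Section \ref{fourier} follows Bogolyubov \cite{bog} and F\o lner \cite{folner}. Section \ref{forms} is a controlled analogue of localization in equivariant $K$-theory \cite{segal}. It twists by a family of flat line bundles, as in Lusztig \cite{lusztig}, and Lemma \ref{laurent} makes explicit a consequence of the splitting theorem for Laurent extensions in $L$-theory (see \cite{ranicki}).

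\section{Slicing controlled complexes}\label{slicing}

In this section we explain how to cut an $n$-dimensional Poincar\'e complex over $\RR^n$ down to a Hermitian form over the origin, and we compute the result for the chains on a cube. All vector spaces and chains have complex coefficients.

\begin{definition}
Let $K$ be a finite cyclic group. A \emph{control space} is a metric space $Y$ with an isometric $K$-action and a $K$-invariant $1$-Lipschitz map $c:Y\to\RR^n$. A \emph{module} over $Y$ is a finite-dimensional unitary representation $W$ of $K$ with an orthogonal decomposition $W=\bigoplus_{y\in Y}W_y$ such that $gW_y=W_{gy}$. Its \emph{support} is $\{y:W_y\neq0\}$. A linear map $W\to W'$ has \emph{propagation at most $\delta$} if its component $W_y\to W'_{y'}$ vanishes whenever $d(y,y')>\delta$.

A \emph{$\delta$-form} is an invertible self-adjoint equivariant operator $B$ on a module such that both $B$ and $B^{-1}$ have propagation at most $\delta$. Its \emph{signature} $\sign B$, in the representation ring $R(K)$, is the positive spectral subspace minus the negative one.
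\end{definition}

The signature depends only on the invariant Hermitian form $\langle B\cdot,\cdot\rangle$. It is additive, and it vanishes if there is an invariant Lagrangian subspace. We never impose bounds on operator norms.

\begin{lemma}\label{double}
Let $\pi,E,E'$ be equivariant operators on $W$ of propagation at most $\delta$, with $\pi$ idempotent and $E,E'$ self-adjoint. Suppose that $E=\pi^*E\pi$, $E'=\pi E'\pi^*$, and $E'E=\pi$. Then there is a $\delta$-form on $W\oplus W$ whose signature is twice that of $E$ on $\im\pi$.
\end{lemma}

\begin{proof}
The matrices
\[
\begin{pmatrix}E&1-\pi^*\\1-\pi&E'\end{pmatrix},\qquad
\begin{pmatrix}E'&1-\pi\\1-\pi^*&E\end{pmatrix}
\]
are mutually inverse. The first is the orthogonal sum of $E$ on $\im\pi$, of $E'$ on $\im\pi^*$, and of a hyperbolic form on $\ker\pi\oplus\ker\pi^*$. The map $E$ is an isometry between the first two summands.
\end{proof}

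Now fix a sequence of groups $K_i$, control spaces $Y_i$, and numbers $0<\delta_i\leq1$. Constants in $O(\cdot)$ are independent of $i$, and ``almost all'' means all but finitely many.

\begin{definition}
Let $\cA$ be the following additive category. Objects are sequences of modules $W_i$ over $Y_i$. Morphisms are sequences of equivariant maps of propagation $O(\delta_i)$, where two sequences are identified if they agree \emph{near the center}: for every $b$, for almost all $i$, they agree on all $(W_i)_y$ with $|c(y)|\leq b$. Taking adjoints defines a duality on $\cA$.

For $Z\subseteq\RR^n$, let $\cA(Z)$ be the full subcategory of objects whose supports are mapped by $c$ to within $O(\delta_i)$ of $Z$. Let $\cT(Z)$ be the homotopy category of bounded chain complexes in $\cA(Z)$, regarded as a full triangulated subcategory of $\cT(\RR^n)$.
\end{definition}

We write $\Witt^j$ for Balmer's triangular Witt groups \emph{tensored with $\QQ$}. They are generated by isomorphisms $A^*[j]\to A$ which are symmetric in the triangulated category. Our dualities are conjugate-linear, so multiplication by $\sqrt{-1}$ exchanges symmetric and skew-symmetric forms. Hence shifting complexes down by one degree identifies $\Witt^{j+1}$ with $\Witt^{j-1}$. We need the following facts.

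\begin{theorem}\label{witt}
Let $\mathcal E$ be an additive category with duality in which $2$ is invertible. Let $\cS\subseteq\cT$ be full triangulated subcategories of its bounded homotopy category $K^b(\mathcal E)$, stable under duality.\\
\indent i.\ If $\cS$ is thick in $\cT$, there is a natural map $\Witt^j(\cT/\cS)\to\Witt^{j+1}(\cS)$. It sends the class of a symmetric morphism in $\cT$ whose cone lies in $\cS$ to the class of a nonsingular symmetric form on that cone.\\
\indent ii.\ If every object of $\cT$ is a summand of an object of $\cS$, then $\Witt^j(\cS)\to\Witt^j(\cT)$ is an isomorphism.\\
\indent iii.\ If $\mathcal E$ is idempotent complete, then $\Witt^0(K^b(\mathcal E))$ is the ordinary Witt group of $\mathcal E$, tensored with $\QQ$.
\end{theorem}

\begin{proof}
Part (i) is the connecting map of the localization sequence, \cite{balmer1} and \cite[Theorem 2.1]{bw}. Part (ii) follows from \cite[Appendix A, Theorem A.2]{hs}, by which the integral kernel and cokernel are killed by $2$. Part (iii) is the main theorem of \cite{balmer2}.
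\end{proof}

Let $Z_j=\RR^j\times\{0\}\subseteq\RR^n$ and $Z_j^\pm=\{x\in Z_j:\pm x_j\geq0\}$.

\begin{lemma}\label{excision}
For $1\leq j\leq n$, the functor $\cT(Z_j^+)/\cT(Z_{j-1})\to\cT(Z_j)/\cT(Z_j^-)$ is an equivalence.
\end{lemma}

\begin{proof}
Let $A\in\cT(Z_j)$ have differential of propagation at most $L\delta_i$. For $b\in\RR$, let $A^{\leq b}$ consist in degree $q$ of the summands at which the $j$th coordinate of $c$ is at most $(b-Lq)\delta_i$. This is a degreewise split subcomplex lying in $\cT(Z_j^-)$, and the quotient lies in $\cT(Z_j^+)$. So the functor is essentially surjective.

If $A\in\cT(Z_j^+)$, then $A^{\leq b}\in\cT(Z_{j-1})$, and any chain map from an object of $\cT(Z_j^-)$ to $A$ factors through $A^{\leq b}$ for large $b$. Such a factorization property implies full faithfulness, by Verdier's criterion \cite[Proposition 10.2.6]{ks}.
\end{proof}

Apply Theorem \ref{witt}(i) to the thick closure of $\cT(Z_{j-1})$ in $\cT(Z_j^+)$, and then Theorem \ref{witt}(ii). Together with Lemma \ref{excision} this gives maps
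\[
\partial_j:\Witt^j(\cT(Z_j))\to\Witt^j\bigl(\cT(Z_j^+)/\cT(Z_{j-1})\bigr)\to\Witt^{j-1}(\cT(Z_{j-1})).
\]
Put $\slice=\partial_1\circ\cdots\circ\partial_n$.

Morphisms in $\cA(Z_0)$ are equal exactly when they are equal for almost all $i$. So a nonsingular form in the idempotent completion of $\cA(Z_0)$ consists, for almost all $i$, of data $(\pi,E,E')$ as in Lemma \ref{double}. By Theorem \ref{witt}(iii), taking signatures defines a homomorphism
\[
\sign:\Witt^0(\cT(Z_0))\to\QQ\otimes\Bigl(\prod_iR(K_i)\Big/\bigoplus_iR(K_i)\Bigr).
\]
The group in parentheses is torsion-free. Clearing denominators and applying Lemma \ref{double} gives the following.

\begin{lemma}\label{realize}
Let $\xi\in\Witt^n(\cT(\RR^n))$. Then there are $O(\delta_i)$-forms $B_i$ over $Y_i$, supported where $|c|=O(\delta_i)$, such that $(\sign B_i)_i$ is a positive integer multiple of $\sign(\slice\xi)$.\qed
\end{lemma}

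Let $\cT'$ denote the \emph{coarse} version of $\cT$, obtained by taking the same groups $K_i$, with $Y_i=\RR^n$ (trivial action, $c=\id$) and $\delta_i=1$. Pushing forward along $c$ gives functors $c_*:\cT(Z)\to\cT'(Z)$ which commute with $\slice$ and $\sign$. Thus the signature in Lemma \ref{realize} can be computed in $\cT'$. For this we use cubical chains, with the oriented cells as an orthonormal basis.

\begin{lemma}\label{carrier}
Let $X$ be a finite cubical complex and $X'$ a cubical grid on $\RR^n$ of mesh at most $\eta$. Let $g:X\to\RR^n$ send each closed cell to a set of diameter at most $\eta$. Say that a linear map $C_*(X)\to C_*(X')$ \emph{follows $g$ within $\eta$} if it sends each cell $\sigma$ to a chain in the $\eta$-neighborhood of $g(\sigma)$. Then, with constants depending only on $n$:\\
\indent i.\ Some augmentation-preserving chain map follows $g$ within $O(\eta)$.\\
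\indent ii.\ Two chain maps which follow $g$ within $\eta$, and which have the same composite with the augmentation, are joined by a chain homotopy following $g$ within $O(\eta)$.
\end{lemma}

\begin{proof}
Assign to $\sigma$ the smallest rectangular subcomplex of $X'$ containing the $\eta$-neighborhood of $g(\sigma)$. This is an acyclic carrier, so both maps are constructed by induction over skeleta.
\end{proof}

Take integers $\rho_i\to\infty$, and meshes which are reciprocals of positive integers. Let $\Gamma_j\in\cT'(Z_j)$ be the chain complex of the corresponding grid on $[-\rho_i,\rho_i]^j$, with trivial action and each cell placed at its center. Pass from a cell to its dual cell, and then translate by minus half the mesh in each coordinate. With the usual signs this is an isomorphism of complexes $\phi_j:\Gamma_j^*[j]\to\Gamma_j$ away from the boundary of the cube, and hence an isomorphism in $\cT'(Z_j)$.

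\begin{lemma}\label{cube}
If $\psi$ is any nonsingular symmetric form $\Gamma_n^*[n]\to\Gamma_n$, then $\sign(\slice[\psi])$ is represented by a sequence whose terms are $\pm1\in R(K_i)$.
\end{lemma}

\begin{proof}
Since $\Gamma_0$ is the trivial one-dimensional representation, it suffices to show that $\partial_j$ takes any form $\psi$ on $\Gamma_j$ to a form on $\Gamma_{j-1}$.

The composite of $\psi\phi_j^{-1}$ with the augmentation takes a constant value $\mu_i$ on the vertices near the center. By Lemma \ref{carrier}(ii), $\psi=\mu\phi_j$ in $\cT'$, and $\mu_i\neq0$ for almost all $i$ because $\psi$ is invertible. Let $q:\Gamma_j\to A$ be the quotient by the cells in $Z_j^-$. It is invertible modulo $\cT'(Z_j^-)$, so $\partial_j[\psi]$ is, up to the shift, a form on the cone of $q\psi q^*=\mu q\phi_jq^*$. Now $\phi_jq^*$ identifies $A^*[j]$ with the subcomplex of cells in $Z_j^+$. Thus $q\phi_jq^*$ is the projection from the chains of $Z_j^+$ to the relative chains of $(Z_j^+,Z_{j-1})$, whose cone is $\Gamma_{j-1}[1]$.
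\end{proof}

\section{Tools applicable to arbitrary bounded sequences}\label{fourier}

The sequences $j\mapsto f(T^jx)$ need not be almost periodic, so their averages need not converge. We therefore fix a translation-invariant mean $\mean$ on $\ell^\infty(\ZZ)$. For bounded $v:\ZZ\to\CC^n$ and $\lambda\in S^1$, put $\hat v(\lambda)=\mean_j(\lambda^{-j}v(j))$. Invariance gives $\mean_j(\lambda^j)=0$ for $\lambda\neq1$.

\begin{lemma}\label{bogolyubov}
Let $S\subseteq\ZZ$ satisfy $\mean(1_S)\geq1/m$. Then there is a set $\Theta\subseteq S^1\setminus\{1\}$ with at most $2m^2$ elements and the following property. If $v$ is bounded and $|v(j+a)-v(j)|\leq r$ for all $j\in\ZZ$ and $a\in S-S$, then
\[
\sup_j|v(j)-\hat v(1)|\leq4r+2m\max_{\lambda\in\Theta}|\hat v(\lambda)|,
\]
where an empty maximum is zero.
\end{lemma}

\begin{proof}
Let $\gamma(a)=\mean(1_S1_{S+a})/\mean(1_S)^2$. This function is nonnegative and supported in $S-S$, and $\gamma(0)\leq m$. Moreover $\gamma-1$ is positive definite, being the autocorrelation of $1_S/\mean(1_S)-1$. By Herglotz's theorem, $\gamma(a)=\int\lambda^{-a}\,d\nu(\lambda)$ for a positive measure $\nu$ of mass at most $m$ with $\nu(\{1\})\geq1$.

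Let $\gamma_0$ be the contribution of the nonatomic part of $\nu$. By Wiener's lemma, the averages of $|\gamma_0|^2$ over long intervals tend to zero uniformly in the position of the interval, so $\mean(|\gamma_0|^2)=0$. It follows that $\mean(\gamma)=\nu(\{1\})$, and that
\[
(Pv)(j):=\frac{\mean_a(\gamma(a)v(j+a))}{\mean(\gamma)}=\sum_\lambda w_\lambda\hat v(\lambda)\lambda^j,\qquad w_\lambda=\frac{\nu(\{\lambda\})}{\nu(\{1\})}.
\]
Here $w_1=1$ and $\sum w_\lambda\leq m$. Since $P$ is an average of translations by elements of $S-S$, we have $w_\lambda\leq1$ and $\|P^2v-v\|\leq2r$.

Let $\Theta=\{\lambda\neq1:w_\lambda\geq\frac1{2m}\}$, and let $s=\sup_j|v(j)-\hat v(1)|$. We have $|\hat v(\lambda)|\leq s$ for $\lambda\neq1$, so
\[
s\leq2r+\sum_{\lambda\neq1}w_\lambda^2|\hat v(\lambda)|\leq2r+m\max_{\lambda\in\Theta}|\hat v(\lambda)|+\tfrac12s.\qedhere
\]
\end{proof}

\section{Existence of small orbits}

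\begin{proof}[Proof of Theorem \ref{general}]
Fix $n$, and suppose that no constant $C$ works.

\subsection{Step 1: A sequence of counterexamples}

For each large integer $i$, choose a counterexample $(V,T,f,r,m,y)$ with $C=i$, translated so that $y=0$. Everything below depends on $i$, which we suppress, except that implied constants are independent of $i$. Since $|f(T^j0)|\leq2$ and $x=0$ does not satisfy the conclusion, we have $r<\frac25$. Put
\begin{equation}\label{delta}
\delta=3e^{-im^2}r\leq1.
\end{equation}
Choose one map from each of the sets in (ii). These finitely many maps are continuous, so every point of $V$ has a neighborhood on which they oscillate by at most $\delta/3$. On this neighborhood \emph{every} $f\circ T^j$ oscillates by at most $\delta$. This is our only use of (ii).

\subsection{Step 2: Construction of the control space}

For $\lambda\in S^1$ and $x\in V$, let $\hat f_\lambda(x)=\mean_j(\lambda^{-j}f(T^jx))$. Then $\hat f_\lambda\circ T=\lambda\hat f_\lambda$. We have $|\hat f_1(x)-x|\leq2$, and $|\hat f_\lambda|\leq2$ for $\lambda\neq1$.

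By (i), there is $S\subseteq\ZZ$ with $\mean(1_S)\geq1/m$ such that $\{f\circ T^j\}_{j\in S}$ has diameter at most $r$. As $T$ is a bijection of $V$, we get $\|f\circ T^{j+a}-f\circ T^j\|\leq r$ for all $j\in\ZZ$ and $a\in S-S$. So Lemma \ref{bogolyubov} gives a set $\Theta$ such that for all $x\in V$,
\begin{equation}\label{orbitbound}
\sup_j|f(T^jx)|\leq4r+|\hat f_1(x)|+2m\max_{\lambda\in\Theta}|\hat f_\lambda(x)|.
\end{equation}
Let $u_1,\ldots,u_l:V\to\CC$ be the coordinates of the $\hat f_\lambda$ for $\lambda\in\Theta$, and let $\lambda_1,\ldots,\lambda_l\neq1$ be their eigenvalues. Thus $l\leq2nm^2$. Give $\RR^n\times\CC^l$ the norm $\max(|y|,|v_1|,\ldots,|v_l|)$, and put
\[
F=(\hat f_1,u_1,\ldots,u_l):V\to\RR^n\times\CC^l.
\]
Let $Y$ be the orbit of $F(V)$ under the diagonal torus $(S^1)^l$, and let $c:Y\to\RR^n$ be the projection.

By Step 1 and the Lebesgue number lemma, there is $h>0$, with $1/h$ an integer, such that
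\begin{equation}\label{osc}
d(Fx,Fx')\leq\delta\quad\text{for }x,x'\in\BB(0,i)\text{ with }|x-x'|\leq h.
\end{equation}
By convexity, points of this ball at distance $O(h)$ have images at distance $O(\delta)$. Let $Q=[-\rho,\rho]^n$ with $\rho=\lfloor(i-1)/\sqrt n\rfloor$, so that $T^jQ\subseteq\BB(0,i)$ for all $j$. Let $\Gamma^0$ be the chain complex of the grid of mesh $h$ on $Q$, and let $D$ be its total dimension.

Only now do we choose the group. By Dirichlet's theorem, for any $\eta>0$ there are $k\geq1$ and $k$th roots of unity $\lambda'_\nu$ with $|\lambda_\nu-\lambda'_\nu|\leq\eta/k$ for all $\nu$. Let the generator $\tau$ of $K=\ZZ/k$ act on $Y$ by $(\lambda'_1,\ldots,\lambda'_l)$, and put $N=k(2D^2+1)$. For $|j|\leq3N$ we have $|\lambda_\nu^j-(\lambda'_\nu)^j|\leq3(2D^2+1)\eta$. Taking $\eta$ small enough, we get $\lambda'_\nu\neq1$ for all $\nu$, and
\begin{equation}\label{shadow}
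d(FT^jx,\tau^jFx)\leq\delta\quad\text{for }x\in V\text{ and }|j|\leq3N.
\end{equation}
We shall apply Section \ref{slicing} to the sequence $(K,Y,\delta)$.

\subsection{Step 3: The action of $T$ on chains}

From now on, identities between maps of chains are asserted only on cells whose distance from $\partial Q$ exceeds a constant depending on $n$. We discard any part of a chain lying outside $Q$. This is harmless, since all our maps move cells by $O(1)$ and we only compose a bounded number of them.

Let $\Gamma$ be the chain complex of a much finer grid on $Q$, of mesh $h'$ with $h/h'$ an integer, and let $\phi:\Gamma^*[n]\to\Gamma$ be the map $\phi_n$ of Section \ref{slicing}. Its transpose is, up to sign, the same map with the opposite translation. So by Lemma \ref{carrier}(ii), after multiplying $\phi$ by $\sqrt{-1}$ if necessary, $\phi$ is symmetric up to a homotopy following the identity within $O(h')$.

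\begin{lemma}\label{chains}
If $h'$ is small enough, there are chain maps $t_j:\Gamma\to\Gamma$ for $|j|\leq3N$, following $T^j$ within $h$, such that $t_0=1$ and:\\
\indent i.\ $t_jt_{j'}\simeq t_{j+j'}$ whenever defined, by a homotopy following $T^{j+j'}$ within $h$.\\
\indent ii.\ $t_j\simeq1$, by a homotopy following the identity within $O(1)$.\\
\indent iii.\ $t_j\phi t_j^*\simeq\phi$, by a homotopy following the identity within $h$.\\
There are also chain maps $s:\Gamma^0\to\Gamma$ and $s':\Gamma\to\Gamma^0$, and a homotopy $ss'\simeq1$, all following the identity within $O(h)$.
\end{lemma}

\begin{proof}
The finitely many maps $T^j$ in question are uniformly continuous on $\BB(0,i)$. So Lemma \ref{carrier}(i) gives augmentation-preserving $t_j$ following $T^j$ within $o(1)$ as $h'\to0$, and $t_jt_{j'}$ follows $T^{j+j'}$ within $o(1)$. Lemma \ref{carrier} now gives (i), (ii), and the last sentence.

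For (iii), note that $t_j^*\sigma$ involves only cells whose images under $T^j$ are within $o(1)$ of $\sigma$. Hence $t_j\phi t_j^*\phi^{-1}$ follows the identity within $o(1)$, and it remains to see that it preserves the augmentation. Under $\phi$, the augmentation corresponds up to a scalar to evaluation of $n$-cochains on the fundamental chain $[Q]$. So we need $t_j[Q]=[Q]$ away from $\partial Q$. This follows from (ii), because there are no $(n+1)$-cells.
\end{proof}

\subsection{Step 4: A homotopy action of $\ZZ/k$}

For a cell $\sigma$, write $F\sigma$ for the value of $F$ at its center. Say that a map of chains or cochains has \emph{type} $a\in\ZZ/k$ if $d(F\sigma',\tau^aF\sigma)=O(\delta)$ whenever its matrix entry from $\sigma$ to $\sigma'$ is nonzero. By (\ref{osc}) and (\ref{shadow}), a map following $T^j$ within $O(h)$, with $|j|\leq3N$, has type $j$. Types add under composition and change sign under adjoints. The essential point is that a linear combination of maps of type $a$ has type $a$ \emph{with the same constant}, however many terms it has. In this step, $\simeq$ between maps of type $a$ denotes a homotopy of type $a$.

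\begin{lemma}\label{action}
There are chain maps $U_a:\Gamma\to\Gamma$ of type $a$, for $a\in\ZZ/k$, such that $U_aU_b\simeq U_{a+b}$ and $\phi U_a^*\simeq U_{-a}\phi$. Each $U_a$ is a linear combination of the $t_j$ whose coefficients sum to $1$.
\end{lemma}

\begin{proof}
Grade $\CC[z^{\pm1}]$ by the exponent modulo $k$, and let $(\sum g_jz^j)^*=\sum\bar g_jz^{-j}$. If $g=\sum g_jz^j$ is homogeneous of degree $a$, with exponents in $[-3N,3N]$, then $t(g):=\sum g_jt_j$ has type $a$. By Lemma \ref{chains}, we have $\phi t_j^*\simeq t_{-j}t_j\phi t_j^*\simeq t_{-j}\phi$. So for homogeneous $g,g'$, provided the exponents stay in range,
\begin{equation}\label{calculus}
t(g)t(g')\simeq t(gg'),\qquad\phi\,t(g)^*\simeq t(g^*)\phi.
\end{equation}

The $D^2+1$ endomorphisms $s't_{kj}s$ of $\Gamma^0$, for $0\leq j\leq D^2$, are linearly dependent. So there is a nonzero $p\in\CC[z^k]$, with exponents at most $kD^2$, such that $s't(p)s=0$. Therefore
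\begin{equation}\label{annihilate}
t(p)\simeq ss't(p)ss'=0.
\end{equation}

Let $q=(z^k-1)pp^*$ and $\mathfrak A=\CC[z^{\pm1}]/(q)$. This algebra inherits the grading and the involution, and it is spanned by $1,z,\ldots,z^{N-1}$. Let $(z^k-1)^\mu$ be the exact power of $z^k-1$ dividing $q$. The Chinese remainder theorem in $\CC[z^{\pm k}]$ gives an idempotent $\epsilon=\epsilon^*\in\mathfrak A$ of degree $0$ with $\epsilon\mathfrak A=\CC[z]/((z^k-1)^\mu)$. Define
\[
w=\epsilon z\sum_{j=0}^{\mu-1}\binom{-1/k}{j}(z^k-1)^j\in\mathfrak A.
\]
This element has degree $1$, and $w^k=\epsilon$. Also $w^*w=\epsilon$, since $w^*w$ is a unipotent $k$th root of unity in $\epsilon\mathfrak A$.

For $a\in\ZZ/k$, represent $\epsilon w^a$ by a homogeneous polynomial $w_a$ with exponents in $[0,N)$, and put $U_a=t(w_a)$. Evaluation at $z=1$ factors through $\epsilon\mathfrak A$, so $w_a(1)=1$. Each of $w_aw_b-w_{a+b}$ and $w_a^*-w_{-a}$ has the form $pg$, where $g$ is homogeneous with exponents in $[-2N,2N]$. By (\ref{calculus}) and (\ref{annihilate}), $t(pg)\simeq t(p)t(g)\simeq0$. One more use of (\ref{calculus}) gives both relations.
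\end{proof}

\subsection{Step 5: An invariant form and its signature}

Let $\tilde\Gamma=\CC[K]\otimes\Gamma$, with $K$ acting on the first factor and with $g\otimes\sigma$ placed at $gF\sigma\in Y$. For a map $\alpha$ of type $a$, define $\tilde\alpha(g\otimes\sigma)=g\tau^{-a}\otimes\alpha\sigma$. This is equivariant and has propagation $O(\delta)$, and $\alpha\mapsto\tilde\alpha$ respects composition and adjoints. We give the differential and $\phi$ type $0$. Since $\rho\to\infty$, the identities of Steps 3 and 4 hold near the center. Hence $\tilde\phi$ is a nonsingular symmetric form on $\tilde\Gamma\in\cT(\RR^n)$.

By Lemma \ref{action}, the endomorphism $e=\frac1k\sum_a\tilde U_a$ satisfies $e^2=e$ and $\tilde\phi e^*=e\tilde\phi$ in $\cT(\RR^n)$. So $(2e-1)\tilde\phi$ is also a nonsingular symmetric form, and we define
\[
\xi=[\tilde\phi]+[(2e-1)\tilde\phi]\in\Witt^n(\cT(\RR^n)).
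\]

\begin{lemma}\label{coarse}
In the coarse category, $c_*\xi=2[\phi]$, where $\phi$ is regarded as a form on $\Gamma_n=\Gamma$ with trivial action.
\end{lemma}

\begin{proof}
The point $c(gF\sigma)$ is within $2$ of the center of $\sigma$, so in $\cT'$ we may move $g\otimes\sigma$ to that center. By Lemma \ref{chains}(ii) and the last sentence of Lemma \ref{action}, each $U_a$ is homotopic to $1$ with propagation $O(1)$. Thus $c_*e$ is the orthogonal projection of $\CC[K]\otimes\Gamma$ onto its $K$-invariant part. The two forms defining $\xi$ both equal $\phi$ on this part, and they cancel on its complement.
\end{proof}

By Lemmas \ref{realize}, \ref{cube} and \ref{coarse}, for almost all $i$ there is an $O(\delta)$-form $B$ over $Y$, supported where $|c|=O(\delta)$, whose signature is a nonzero multiple of the trivial representation. The $l$ complex coordinates on $Y$ transform by characters taking the values $\lambda'_\nu\neq1$ at $\tau$. So Lemma \ref{fixed} below gives a point in the support of $B$ at which all these coordinates are $O(\kappa^l\delta)$. By the definition of $Y$, there is $x\in V$ with
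\[
|\hat f_1(x)|=O(\delta),\qquad|u_\nu(x)|=O(\kappa^{2nm^2}\delta)\quad(1\leq\nu\leq l).
\]
Now (\ref{delta}) and (\ref{orbitbound}) give
\[
\sup_j|f(T^jx)|\leq4r+O\bigl(m\kappa^{2nm^2}e^{-im^2}\bigr)r.
\]
For large $i$ this is at most $5r$, whatever the value of $m\geq1$. This contradicts the choice made in Step 1.
\end{proof}

\section{Actions of $\ZZ/k$ on controlled Hermitian forms}\label{forms}

In this section, $K=\ZZ/k$ has generator $\tau$, the control space $Y$ is fixed, and all implied constants are absolute. In particular they do not depend on $k$, which was not bounded in Step 2.

\begin{lemma}\label{fixed}
There is an absolute constant $\kappa\geq1$ with the following property. Let $u_1,\ldots,u_l:Y\to\CC$ be $1$-Lipschitz, with $u_\nu(gy)=\chi_\nu(g)u_\nu(y)$ for nontrivial characters $\chi_\nu$ of $K$. Let $B$ be a $\delta$-form such that the character of $\sign B$ does not vanish at $\tau$. Then the support of $B$ contains a point at which $|u_\nu|\leq\kappa^l\delta$ for all $\nu$.
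\end{lemma}

We treat one function $u$ at a time. Away from its zeros, the argument of $u$ lets us deform $B$ to its twist by $\chi^{-1}$ through a family $\beta(z)$. The next lemma compares two members of such a family by a formula whose length does not depend on the degree of $\beta$.

Let $W$ be a finite-dimensional Hilbert space with an invertible self-adjoint operator $B$. Let $M\geq4$ be an integer and $\zeta=\exp(2\pi\sqrt{-1}/M)$. For an interval $I$, let $P_I$ be the projection of $W[z^{\pm1}]$ onto the space $W_I$ of Laurent polynomials with exponents in $I$. Define $\Lambda:W[z^{\pm1}]\to W_{(-M,M]}$ on coefficients by
\[
(\Lambda v)_b=\sum_{-M\leq a<b}(\zeta^{a-b}-1)v_a.
\]
Its restriction to $W_{[-M,M)}$ is triangular with nonzero diagonal, and we write $\Lambda^{-1}$ for the inverse of this restriction. Put
\[
\hat W=W\oplus W\oplus W_{(-M,M]}\oplus W_{(-M,M]},\qquad E=B\oplus(-B)\oplus\begin{pmatrix}0&-1\\-1&0\end{pmatrix},
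\]
and write $\alpha^\dagger=E^{-1}\alpha^*E$. Given any $\beta,\beta'\in\operatorname{End}(W)[z^{\pm1}]$ and $\theta\in\operatorname{End}(W)$, define
\begin{equation}\label{formulas}
\begin{aligned}
\iota(v)&=\bigl(\theta v(\zeta),\ v(1),\ \Lambda v,\ P_{(-M,M]}\beta v\bigr)\in\hat W,\\
\varrho(x_1,x_2,x_3,x_4)&=P_{<0}\Lambda^{-1}x_3+P_{\geq0}\beta'x_4\in W[z^{\pm1}],\\
\epsilon&=1-P_{<-M}-\beta'P_{>M}\beta,\\
p&=\iota\epsilon\varrho,\qquad J=p-p^\dagger.
\end{aligned}
\end{equation}
Clearly $J^\dagger=-J$.

\begin{lemma}\label{laurent}
Let $\gamma$ be a self-adjoint operator on $W$ whose eigenvalues are integers in an interval of length at most $M/2$. If $\beta=z^\gamma Bz^{-\gamma}$, $\beta'=\beta^{-1}$ and $\theta=\zeta^{-\gamma}$, then $J^2=1$.
\end{lemma}

\begin{proof}
Both $\beta$ and $\beta'$ have exponents in $[-M/2,M/2]$. So the idempotents $P_{<-M}$ and $\beta'P_{>M}\beta$ annihilate each other, and $\epsilon$ is an idempotent with image
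\[
L=\{v:P_{<-M}v=0,\ P_{>M}\beta v=0\}.
\]
The operator $z^\gamma P_{>M}z^{-\gamma}$ commutes with $\beta$, and $\Delta=P_{>M}-z^\gamma P_{>M}z^{-\gamma}$ has finite rank. Thus $\epsilon=P_{[-M,M]}+\Delta-\beta^{-1}\Delta\beta$. Taking traces gives $\dim L=(2M+1)\dim W=\frac12\dim\hat W$. Since $P_{\geq0}\beta'P_{\leq-M}=0$, we have $\varrho\iota v=v$ for $v\in L$. Hence $p$ is an idempotent whose image $\iota L$ has half the dimension of $\hat W$.

We claim that $\iota L$ is isotropic for $E$. Let $v,w\in L$, and for $|z|=1$ write
\[
\sum_jg_jz^j=\langle\beta(z)v(z),w(z)\rangle=\langle v(z),\beta(z)w(z)\rangle.
\]
For $j<0$, the last expression gives $g_j=\sum_{a-b=j}\langle v_a,(\beta w)_b\rangle$, where only $-M\leq a<b\leq M$ contribute. Therefore $\sum_{j<0}(\zeta^j-1)g_j=\langle\Lambda v,\beta w\rangle$. In the same way, the middle expression gives $\sum_{j>0}(\zeta^j-1)g_j=\langle\beta v,\Lambda w\rangle$. Adding these, we obtain
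\[
\langle B\theta v(\zeta),\theta w(\zeta)\rangle-\langle Bv(1),w(1)\rangle=\langle\Lambda v,\beta w\rangle+\langle\beta v,\Lambda w\rangle,
\]
which says that $\langle E\iota v,\iota w\rangle=0$.

So $\im p$ is Lagrangian, that is, $\ker p^\dagger=\im p$. This gives $p^\dagger p=0$ and $(1-p)(1-p^\dagger)=0$. Hence $J^2=p+p^\dagger-pp^\dagger=1$.
\end{proof}

\begin{lemma}\label{onestep}
There is an absolute constant $\kappa\geq1$ with the following property. Let $u:Y\to\CC$ be $1$-Lipschitz with $u(gy)=\chi(g)u(y)$, and let $B$ be a $\delta$-form on $W$. Then there is a $\kappa\delta$-form, supported on the part of the support of $W$ where $|u|\leq\kappa\delta$, whose signature is $4(\chi^{-1}-1)\sign B$.
\end{lemma}

\begin{proof}
Take $M=4k$. Where $u(y)\neq0$, let $\psi(y)=\lfloor M\arg u(y)/2\pi\rfloor\in\ZZ/M$. Then $\zeta^{\psi(gy)}=\chi(g)\zeta^{\psi(y)}$. Define $\beta$ by multiplying the component $W_y\to W_{y'}$ of $B$ by $z^j$, where $j\in(-M/2,M/2]$ represents $\psi(y')-\psi(y)$. Define $\beta'$ from $B^{-1}$ in the same way, and let $\theta$ be multiplication by $\zeta^{-\psi(y)}$ on $W_y$. In all three, components involving a zero of $u$ are set equal to zero.

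Regard $\hat W$ as a module with the same support as $W$, with the action on the first summand twisted by $\chi^{-1}$. Then $E$ is a $\delta$-form with $\sign E=(\chi^{-1}-1)\sign B$. The operator $J$ given by (\ref{formulas}) is equivariant. It has propagation $O(\delta)$, because the projections, the evaluations, $\theta$ and $\Lambda^{\pm1}$ have propagation zero.

We claim that $J^2=1$ on $\hat W_y$ whenever $|u(y)|\geq\kappa_1\delta$, for a suitable absolute constant $\kappa_1$. Indeed, the restriction of $J^2$ to $\hat W_y$ involves only components of $\beta,\beta',\theta$ in a ball of radius $O(\delta)$ about $y$. If $\kappa_1$ is large, then $\arg u$ varies by less than $1$ on this ball. So on this ball $\psi$ lifts to an integer-valued function $\gamma$ with values in an interval of length less than $M/2$. Extend $\gamma$ arbitrarily to $Y$, with values in the same interval. Then $\beta,\beta',\theta$ agree on the ball with the operators of Lemma \ref{laurent}, which proves the claim.

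We now use $J$ to split off a hyperbolic form. Put $e_\pm=\frac12(1\pm J)$, so that $e_\pm^\dagger=e_\mp$. On $\hat W\oplus\hat W$ define
\[
\EE=\begin{pmatrix}E&0\\0&E\end{pmatrix},\qquad H=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\Phi=\begin{pmatrix}e_+&e_-\\e_-&e_+\end{pmatrix}\begin{pmatrix}1&0\\0&E^{-1}\end{pmatrix}.
\]
Where $J^2=1$, the $e_\pm$ are complementary idempotents. Multiplying out, we find that
\begin{equation}\label{hyperbolic}
\Phi^*\EE\Phi=H,\qquad\Phi H\Phi^*\EE=1
\end{equation}
on all summands with $|u|\geq\kappa_2\delta$, for some absolute $\kappa_2$. Let $P$ be the projection onto these summands, which is equivariant and commutes with $H$. By the first identity in (\ref{hyperbolic}), $\Phi$ embeds the hyperbolic form $(\im P,H)$ isometrically in $\EE$. The $\EE$-orthogonal projection onto the complement of its image is
\[
\pi=1-\Phi HP\Phi^*\EE.
\]
So $\EE$ has signature $2(\chi^{-1}-1)\sign B$ on $\im\pi$.

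By the second identity in (\ref{hyperbolic}), there is an absolute $\kappa_3$ such that both $\pi$ and $\pi^*=\EE\pi\EE^{-1}$ vanish on the summands with $|u|>\kappa_3\delta$. Hence $\pi$, $\EE\pi=\pi^*\EE\pi$ and $\pi\EE^{-1}=\pi\EE^{-1}\pi^*$ are operators of propagation $O(\delta)$ on the submodule where $|u|\leq\kappa_3\delta$. Applying Lemma \ref{double} to them gives the required form.
\end{proof}

\begin{proof}[Proof of Lemma \ref{fixed}]
Apply Lemma \ref{onestep} to $u_1,\ldots,u_l$ in turn. The resulting form is supported on the part of the support of $B$ where $|u_\nu|\leq\kappa^\nu\delta$ for all $\nu$. Its signature is $4^l\prod_\nu(\chi_\nu^{-1}-1)\cdot\sign B$, whose character does not vanish at $\tau$. Its support is therefore nonempty.
\end{proof}

\begin{thebibliography}{99}

\bibitem{balmer1}
P.~Balmer.
Triangular Witt groups. Part I: The 12-term localization exact sequence.
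{\em $K$-Theory}, 19:311--363, 2000.

\bibitem{balmer2}
P.~Balmer.
Triangular Witt groups. Part II: From usual to derived.
{\em Math. Z.}, 236:351--382, 2001.

\bibitem{bw}
P.~Balmer and C.~Walter.
A Gersten--Witt spectral sequence for regular schemes.
{\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 35:127--152, 2002.

\bibitem{bm}
S.~Bochner and D.~Montgomery.
Locally compact groups of differentiable transformations.
{\em Ann. of Math. (2)}, 47:639--653, 1946.

\bibitem{bog}
N.~Bogolio\`uboff.
Sur quelques propri\'et\'es arithm\'etiques des presque-p\'eriodes.
{\em Ann. Chaire Phys. Math. Kiev}, 4:185--205, 1939.

\bibitem{cp}
G.~Carlsson and E.~K. Pedersen.
Controlled algebra and the Novikov conjectures for $K$- and $L$-theory.
{\em Topology}, 34:731--758, 1995.

\bibitem{folner}
E.~F\o lner.
Generalization of a theorem of Bogolio\`uboff to topological abelian groups.
{\em Math. Scand.}, 2:5--18, 1954.

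\bibitem{hs}
J.~Hornbostel and M.~Schlichting.
Localization in Hermitian $K$-theory of rings.
{\em J. London Math. Soc. (2)}, 70:77--124, 2004.

\bibitem{ks}
M.~Kashiwara and P.~Schapira.
{\em Categories and sheaves}.
Springer, 2006.

\bibitem{kr}
K.~M. Kuperberg and C.~S. Reed.
A dynamical system on $\RR^3$ with uniformly bounded trajectories and no compact trajectories.
{\em Proc. Amer. Math. Soc.}, 106:1095--1097, 1989.

\bibitem{lusztig}
G.~Lusztig.
Novikov's higher signature and families of elliptic operators.
{\em J. Differential Geom.}, 7:229--256, 1972.

\bibitem{martin}
G.~J. Martin.
The Hilbert--Smith conjecture for quasiconformal actions.
{\em Electron. Res. Announc. Amer. Math. Soc.}, 5:66--70, 1999.

\bibitem{mz}
D.~Montgomery and L.~Zippin.
{\em Topological transformation groups}.
Interscience, 1955.

\bibitem{newman}
M.~H.~A. Newman.
A theorem on periodic transformations of spaces.
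{\em Quart. J. Math.}, os-2:1--8, 1931.

\bibitem{openai}
OpenAI.
The Hilbert--Smith conjecture in every finite dimension.
Preprint, 23 September 2026. \texttt{github.com/openai/math}.

\bibitem{pardon}
J.~Pardon.
The Hilbert--Smith conjecture for three-manifolds.
{\em J. Amer. Math. Soc.}, 26:879--899, 2013.

\bibitem{ranicki}
A.~Ranicki.
{\em Lower $K$- and $L$-theory}.
London Math. Soc. Lecture Note Ser. 178, Cambridge University Press, 1992.

\bibitem{rw}
A.~Ranicki and M.~Weiss.
On the construction and topological invariance of the Pontryagin classes.
{\em Geom. Dedicata}, 148:309--343, 2010.

\bibitem{rs}
D.~Repov\v s and E.~\v S\v cepin.
A proof of the Hilbert--Smith conjecture for actions by Lipschitz maps.
{\em Math. Ann.}, 308:361--364, 1997.

\bibitem{segal}
G.~Segal.
Equivariant $K$-theory.
{\em Inst. Hautes \'Etudes Sci. Publ. Math.}, 34:129--151, 1968.

\end{thebibliography}

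\end{document}
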